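\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Cor}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\1}{\mathbf 1}
\newcommand{\gc}{\gamma_c}
\newcommand{\distto}{\stackrel{\mathrm d}{\to}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[Stable limits for Fourier coefficients of multiplicative chaos]{Stable limit laws for the Fourier coefficients of Gaussian multiplicative chaos}
\author{Claude}
\date{Autonomous unpublished manuscript}
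\subjclass[2020]{Primary: 60G57. Secondary: 60F05, 60G52, 42B05}
\keywords{Derivative martingale; Fourier coefficient; Gaussian multiplicative chaos; stable distribution}

\begin{abstract}
Let $M$ be a Gaussian multiplicative chaos on the $d$-dimensional torus with parameter $\gamma\in[\sqrt{d/2},\sqrt{2d})$. We show that its Fourier coefficients, after an explicit normalization, converge jointly with the underlying field to those of an isotropic stable noise of index $\sqrt{2d}/\gamma$. The noise is controlled by the critical chaos of the same field. For smooth covariance remainders, this proves two conjectures of Arguin and Hamdan and identifies the limits.
\end{abstract}

\maketitle

\section{Introduction and main result}

\subsection{Introduction}

Gaussian multiplicative chaos is the random measure obtained by exponentiating a logarithmically correlated Gaussian field. It is the continuum counterpart of the limit of Biggins' martingale, and it occurs in turbulence, random geometry and random matrix theory; see the survey \cite{RV}.

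The measure is singular, yet its Fourier coefficients tend to zero \cite{GV}. One would like to know their exact size and their limit law. On the circle, where the critical parameter is $\sqrt2$, this is known for $\gamma<1/\sqrt2$ \cite{GV} and for $\gamma=\sqrt2$ \cite{CCFG}. For the remaining parameters, Arguin and Hamdan \cite[Conjectures 1.2 and 1.4]{AH} predicted that the $n$th coefficient $c_n$ of the chaos on $[0,1]$ is such that
\[
n^{1/4}(\log n)^{1/4}|c_n|\qquad\text{and}\qquad n^{(\sqrt2-\gamma)^2/2}(\log n)^{3\gamma/(2\sqrt2)}|c_n|
\]
have nontrivial limit laws for $\gamma=1/\sqrt2$ and $1/\sqrt2<\gamma<\sqrt2$, respectively.

We prove both predictions, on the interval and on tori of every dimension, for fields with a smooth covariance remainder. The limits are stable laws with a random scale given by the critical chaos.

\subsection{Model description}

Let $\T^d=\R^d/\Z^d$, with distance $|x-y|$, and put $\gc=\sqrt{2d}$. Let $\Phi$ be a real centered Gaussian generalized field on $\T^d$. We assume that its covariance $K_\Phi$ is smooth off the diagonal and that, near the diagonal,
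\[
K_\Phi(x,y)=\log\frac1{|x-y|}+g(x,y)\qquad\text{with $g$ smooth.}
\]
Let $\Phi_\varepsilon$ be the convolution of $\Phi$ with a smooth mollifier at scale $\varepsilon$. The chaos with parameter $\gamma\in(0,\gc)$ and the critical chaos are the weak limits in probability
\begin{align*}
M(dx)&=\lim_{\varepsilon\downarrow0}e^{\gamma\Phi_\varepsilon(x)-\frac{\gamma^2}2\Var\Phi_\varepsilon(x)}\,dx,\\
M'(dx)&=\lim_{\varepsilon\downarrow0}\sqrt{\tfrac\pi2\log\tfrac1\varepsilon}\;e^{\gc\Phi_\varepsilon(x)-d\Var\Phi_\varepsilon(x)}\,dx .
\end{align*}
Both are almost surely finite, nonzero and without atoms \cite{RV,DRSV1,JSW,Lac}. We write
\[
\chi_n(x)=e^{2\pi i n\cdot x},\qquad c_n=\int\chi_n\,dM,\qquad n\in\Z^d .
\]

\subsection{The main result}

From now on $\gc/2\le\gamma<\gc$, so that $\alpha=\gc/\gamma\in(1,2]$. For $t\ge0$ set
\[
a(t)=e^{(\gc-\gamma)^2t/2}\times
\begin{cases}(1+t)^{3/(2\alpha)}&\text{if }\alpha<2,\\ (1+t)^{1/4}&\text{if }\alpha=2.\end{cases}
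\]
For complex-valued $f$ and $n\neq0$ define
\[
F_n(f)=a(\log|n|)\int f\chi_n\,dM,\qquad
\cM(dx)=e^{\gc(\gc-\gamma)g(x,x)/2}M'(dx).
\]
Let $S_\alpha$ be a complex random variable, independent of $\Phi$, with $\E[e^{i\re(\theta S_\alpha)}]=e^{-|\theta|^\alpha}$ for $\theta\in\mathbb C$.

\begin{Theorem}\label{T:main}
There is a constant $\sigma\in(0,\infty)$, depending only on $d$ and $\gamma$, such that for every smooth $f:\T^d\to\mathbb C$ and every bounded measurable function $Y$ of $\Phi$,
\begin{equation}\label{e:main}
\lim_{|n|\to\infty}\E\big[Ye^{i\re F_n(f)}\big]=\E\Big[Y\exp\Big(-\sigma\int|f|^\alpha\,d\cM\Big)\Big].
\end{equation}
If $\alpha=2$, then $\sigma=1/\sqrt{8\pi}$.
\end{Theorem}

\begin{Rem}
As $F_n$ is linear, \eqref{e:main} gives convergence of the finite-dimensional distributions of $F_n$, jointly with $\Phi$. Given $\Phi$, the limit is an isotropic $\alpha$-stable noise with control measure $\sigma\cM$. Taking $f=\chi_m$, we see that $(a(\log|n|)c_{n+m})_{m\in\Z^d}$ converges to the stationary sequence of Fourier coefficients of this noise. For $\alpha<2$ we obtain $\sigma$ as a limit and have no closed formula for it.
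\end{Rem}

For a single coefficient the result reads as follows.

\begin{Cor}\label{C:one}
As $|n|\to\infty$,
\[
a(\log|n|)\,c_n\distto(\sigma\cM(\T^d))^{1/\alpha}S_\alpha ,
\]
and the absolute moments of every order in $(0,\alpha)$ converge.
\end{Cor}

\begin{Cor}\label{C:int}
Let $d=1$, and let $\Phi$ be instead a field on $[0,1]$ with covariance $\log(1/|x-y|)+g(x,y)$, where the distance is Euclidean and $g\in C^\infty([0,1]^2)$. Then, as $\xi\to\infty$ through real values,
\[
a(\log\xi)\int_0^1e^{2\pi i\xi x}M(dx)\distto(\sigma\cM([0,1]))^{1/\alpha}S_\alpha .
\]
\end{Cor}

\subsection{Related literature}

Garban and Vargas \cite{GV} obtained a Gaussian mixture as the limit on the circle for $\gamma<1/\sqrt2$, and expected different behavior from that value on. The polynomial rate of decay, that is, the Fourier dimension, was found by Lin, Qiu and Tan \cite{LQT} for $d=1$, and by Chen, Lin and Qiu \cite{CLQ} and Orsoni and Verreault \cite{OV} on tori. These results determine neither the logarithmic factor nor a limit law. At $\gamma=\gc$, Wong \cite{Wong} proved tightness of $\sqrt{\log|n|}\,c_n$, and Cai, Chen, Fang and Guo \cite{CCFG} identified a Cauchy mixture as the limit on the circle. Together with \cite{GV,CCFG}, Theorem \ref{T:main} gives the limit law on the circle for all $\gamma\in(0,\sqrt2]$.

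For $b$-adic cascades, Chen, Han, Qiu and Wang \cite{CHQW} found limit laws in three regimes along the frequencies $b^j$, which are adapted to the tree. Gaussian limits with a variance given by critical chaos, as in our case $\alpha=2$, also occur for complex and holomorphic chaos \cite{Lac2,AN}.

Our plan comes from the work of Iksanov, Kolesko and Meiners \cite{IKM} on Biggins' martingale. They first control tails through the martingale increments. They then condition on the past and treat the rest as a triangular array, whose stable limit is scaled by the martingale limit at $\alpha$ times the original parameter. Here that parameter is $\alpha\gamma=\gc$, and the heavy tail is not assumed but is produced by the maxima of the field.

Several tools are borrowed as well. Integration by parts within a finite-range decomposition is used in \cite{OV}. The logarithmic barrier and its treatment by Bessel processes follow Roberts \cite{Rob}. Conditioning at an early time and separating boxes by corridors is standard in the study of extremes \cite{Aid,BDZ,Mad,MRV}. The decomposition of the field around a point is from \cite{DRSV1}, and the shape of the field near its maxima is studied in \cite{BH}. The change of covariance follows \cite{JSW,CCFG}.

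\subsection{Heuristics}

This subsection is informal and is not used later. Let $t=\log|n|$, and let $X_t$ be the field cut off at the wavelength $e^{-t}$. Much coarser scales are averaged out by $\chi_n$. Thus $c_n$ resembles a sum, over cells of side $e^{-t}$, of nearly independent centered variables with weights $e^{-dt}e^{\gamma X_t-\gamma^2t/2}$. Up to a deterministic factor, the sum of the squared weights approximates a chaos with parameter $2\gamma$.

If $2\gamma=\gc$, no weight dominates and the limit is conditionally Gaussian. The factor $\sqrt t$ in the definition of $M'$ explains the factor $t^{1/4}$ in $a(t)$.

If $2\gamma>\gc$, the sum is governed by the cells where $X_t$ is near its maximum $\gc t-\frac3{2\gc}\log t$, and the weight of such a cell is of order $1/a(t)$. Given the coarse field, the chance that a small box $B$ contains a point exceeding this level by $z$ is about $M'(B)e^{-\gc z}$. So $B$ contributes more than $y$ to $a(t)c_n$ with probability about $M'(B)y^{-\alpha}$, and with a uniform phase. Summing over boxes suggests \eqref{e:main}.

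\subsection{Examples}

For the free field on the circle, $K_\Phi(x,y)=-\log|e^{2\pi ix}-e^{2\pi iy}|$ and $g(x,x)=-\log2\pi$. By the critical Fyodorov--Bouchaud formula \cite{Remy,CN}, $M'(\T)$ has the law of $1/(\sqrt2\,\mathsf E)$, where $\mathsf E$ is standard exponential. Hence, for $1/\sqrt2<\gamma<\sqrt2$,
\[
n^{(\sqrt2-\gamma)^2/2}(\log n)^{3\gamma/(2\sqrt2)}c_n\distto C_\gamma\,\mathsf E^{-\gamma/\sqrt2}S_{\sqrt2/\gamma}
\]
with independent factors and a constant $C_\gamma>0$. For $\gamma=1/\sqrt2$ the limit is explicit:
\[
\lim_{n\to\infty}\Prob\big(\sqrt{n\log n}\,|c_n|^2>y\big)=\frac1{1+\sqrt2\,\pi y},\qquad y\ge0 .
\]
The Gaussian free field on $\T^2$ also satisfies our assumptions, so Theorem \ref{T:main} covers the Liouville measure of the flat torus for $1\le\gamma<2$.

\section{Tail behavior of the Fourier coefficients}\label{s:tail}

Until the last step of the proof of Theorem \ref{T:main} we work with one reference field. Fix a smooth, nonnegative, radially nonincreasing, positive definite function $k$ on $\R^d$ with $k(0)=1$ and support in $\{|y|<1/2\}$. A normalized convolution square of a radial bump will do. Then $k(y)<1$ for $y\ne0$, and $1-k(y)\le C|y|^2$. Let $X_s(x)$, $s\ge0$, $x\in\T^d$, be the continuous centered Gaussian field, smooth in $x$, with
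\[
\E[X_s(x)X_{s'}(x')]=\int_0^{s\wedge s'}k(e^u(x-x'))\,du ,
\]
where $x-x'$ is represented in $[-\frac12,\frac12)^d$. The reference field $X_\infty$ has covariance $K(x-x')$, where $K(y)=\int_0^\infty k(e^uy)\,du$. For $|y|\le1$,
\[
K(y)=\log\frac1{|y|}+g_0+\int_0^1\frac{1-k(vy)}v\,dv
\]
with a constant $g_0$. So $X_\infty$ satisfies our assumptions, with $g(x,x)=g_0$.

Let $(\F_s)$ be the filtration of $X$, and let $\Prob_s$, $\E_s$ denote conditioning on $\F_s$. The increments $(X_{s+u}-X_s)_{u\ge0}$ are independent of $\F_s$ and have two further properties.

\emph{Finite range.} Their restrictions to sets at mutual distance at least $e^{-s}/2$ are independent.

\emph{Scaling.} Evaluated at $x+e^{-s}Oy$, $|y|\le e^s/4$, their law does not depend on $s$, $x$ or the orthogonal matrix $O$.

Put $\lambda=3/(2\gc)$ and $\mu(v)=\gc v-\lambda\log(1+v)$. We use three known facts. They are usually stated on $\R^d$, and carry over because our field has the law of the Euclidean one on balls of radius $1/4$.
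\begin{enumerate}
\item[(K1)] The measures $M_s(dx)=e^{\gamma X_s(x)-\gamma^2s/2}dx$ form a martingale closed by $M$. We have $M=e^{\gamma X_s-\gamma^2s/2}M^{(s)}$, where $M^{(s)}$ is the chaos of $X_\infty-X_s$. The total mass of $M$ has finite moments of all positive orders below $\alpha^2=2d/\gamma^2$ \cite{RV}.
\item[(K2)] Both $(\gc s-X_s)e^{\gc X_s-ds}dx$ and $\sqrt{\pi s/2}\,e^{\gc X_s-ds}dx$ converge weakly in probability to $M'$ as $s\to\infty$ \cite{DRSV1,DRSV2,Lac}.
\item[(K3)] The family $(\max_xX_s(x)-\mu(s))_{s\ge1}$ is tight \cite{Aco,Mad}.
\end{enumerate}

We always write $t=\log|n|$ and $\|\cdot\|_\kappa$ for the norm of $L^\kappa(\Prob)$. Set
\[
F_{n,s}(f)=a(t)\int f\chi_n\,dM_s,\qquad [f]_s=\|f\|_{L^2}+e^{-s/4}\|f\|_{C^d}.
\]

\begin{Theorem}\label{T:tail}
Let $1\le\kappa<\alpha$. For the reference field there is $C<\infty$ such that, for all smooth $f$, all $|n|\ge3$ and $1\le s\le t$,
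\begin{equation}\label{e:tail}
\|F_n(f)\|_\kappa\le C[f]_t\qquad\text{and}\qquad\|F_{n,s}(f)\|_\kappa\le Ce^{-d(t-s)/2}[f]_s .
\end{equation}
If $d=1$, then $f$ may be replaced on the left-hand sides by $f\1_I$, for any interval $I$.
\end{Theorem}

\begin{Rem}
The first bound gives $\Prob(|F_n(f)|>y)=O(y^{-\kappa})$ uniformly in $n$, with no loss in the normalization. The second shows that scales much coarser than the wavelength are negligible.
\end{Rem}

Section \ref{s:ptail} contains the proof of Theorem \ref{T:tail}. Theorem \ref{T:main} and its corollaries are proved in Section \ref{s:pmain}.

\section{Proof of Theorem \ref{T:tail}}\label{s:ptail}

If $\alpha<2$, fix $p\in(\alpha,2]$ with $p<\alpha^2$. If $\alpha=2$, let $p=2$. In this section, constants $C$ depend only on $d$, $\gamma$, $k$ and the exponents involved. For bounded measurable $w$ put
\[
\Xi_s(w)=e^{ds}\int w(x)\,(M^{(s)}(dx)-dx),\qquad\|w\|_{q,s}^q=e^{ds}\int|w|^q\,dx .
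\]
With the weight $w_s=a(s)e^{-ds}e^{\gamma X_s-\gamma^2s/2}$, (K1) gives
\begin{equation}\label{e:split}
F_n(f)=F_{n,s}(f)+\frac{a(t)}{a(s)}\,\Xi_s(f\chi_nw_s).
\end{equation}
For $s,A\ge1$ and $0\le u\le s$ define
\[
R_u(x)=A+\mu(s)-\mu(s-u)-X_u(x),
\]
and let $\Omega_{s,A}\in\F_s$ be the event that $R_u(x)>0$ for all $u\le s$ and all $x$. Then
\begin{equation}\label{e:w}
w_s=e^{\gamma(A-R_s)}\ \text{ if }\alpha<2,\qquad w_s=(1+s)^{-1/2}e^{\gamma(A-R_s)}\ \text{ if }\alpha=2 .
\end{equation}
Divide $\T^d$ into cubes $Q$ of side $1/(2\lfloor e^s\rfloor)\in[e^{-s}/2,e^{-s}]$, called $s$-cells.

\begin{Lemma}\label{L:mom}
Let $1<q<\alpha^2$ and let $w$ be deterministic. Then
\[
\sum_Q\E|\Xi_s(w\1_Q)|^q\le C\|w\|_{q,s}^q .
\]
If moreover $q\le2$, then $\E|\Xi_s(w)|^q\le C\|w\|_{q,s}^q$.
\end{Lemma}

\begin{proof}
Let $m=e^{ds}M^{(s)}$, and let $B_x$ be the ball of radius $\sqrt d\,e^{-s}$ about $x$. By H\"older's inequality,
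\[
\Big|\int_Qw\,dm\Big|^q\le\int_Q|w(x)|^q\,m(B_x)^{q-1}m(dx).
\]
The measure $\E[m(B_x)^{q-1}m(dx)]$ is translation invariant. By (K1) and scaling it gives bounded mass to a cell, so it is at most $Ce^{ds}dx$. Jensen's inequality handles the Lebesgue part of $\Xi_s$, and the first claim follows.

Now sort the cells into $2^d$ classes according to the parities of their coordinates. Within a class, the variables $\Xi_s(w\1_Q)$ are independent and centered. The second claim follows by applying the inequality $\E|\sum\xi_j|^q\le2\sum\E|\xi_j|^q$ of \cite{vBE} to their real and imaginary parts.
\end{proof}

The transition density of Brownian motion killed at $0$ is
\[
\mathsf p_T(b,z)=(2\pi T)^{-1/2}e^{-(b-z)^2/(2T)}(1-e^{-2bz/T}).
\]
A Brownian bridge of length $T$ from $z>0$ to $b>0$, conditioned to stay positive, is a three-dimensional Bessel bridge. It can be written as
\begin{equation}\label{e:bridge}
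\rho^T_v=\big|(1-\tfrac vT)z\mathbf e+\tfrac vTb\Theta+\beta_v\big|,\qquad\beta_v=W_v-\tfrac vTW_T .
\end{equation}
Here $W$ is a Brownian motion in $\R^3$, $\mathbf e$ is a fixed unit vector, and $\Theta$ is a random unit vector independent of $W$. Integrals of smooth functions against continuous paths are understood through integration by parts.

\begin{Lemma}\label{L:path}
Let $0\le u_0<u_1\le s$ and $T=u_1-u_0$. On $\{R_{u_0}(x)=b\}$, where $b>0$, we have for every measurable $G\ge0$
\begin{multline}\label{e:path}
e^{dT}\,\E_{u_0}\big[G\big((R_{u_1-v}(x))_{v\le T}\big);\,R_\cdot(x)>0\text{ on }[u_0,u_1]\big]\\
=\Big(\frac{1+s-u_0}{1+s-u_1}\Big)^{3/2}\int_0^\infty e^{\gc(z-b)}\,\mathsf p_T(b,z)\,\E[G(\rho^T)\cE_T]\,dz,
\end{multline}
where $\cE_T=\exp(\int_0^Th\,d\rho^T-\frac12\int_0^Th^2dv)$ and $h(v)=\lambda/(1+s-u_1+v)$. Moreover,
\begin{equation}\label{e:pathbd}
\cE_T\le Ce^{(b-z)^2/(4T)+J},\qquad\mathsf p_T(b,z)\,\cE_T\le C\frac{bz}{T^{3/2}}\,e^{-(b-z)^2/(4T)+J},
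\end{equation}
where each exponential moment of $J=\lambda\int_0^T(1+v)^{-2}|\beta_v|\,dv$ is bounded uniformly in $T$.
\end{Lemma}

\begin{proof}
The process $R_u(x)$ is a Brownian motion with drift $\gc-\lambda/(1+s-u)$. Since $\gc^2/2=d$ and $\gc\lambda=3/2$, its density with respect to Wiener measure on $[u_0,u_1]$ is
\[
e^{\gc(z-b)-dT}\Big(\frac{1+s-u_0}{1+s-u_1}\Big)^{3/2}\cE_T ,
\]
with $z$ the endpoint and $\cE_T$ evaluated at the reversed path. Conditioning on $z$ gives \eqref{e:path}.

By \eqref{e:bridge}, $\rho^T_v-z\le(b-z)v/T+|\beta_v|$. As $h$ decreases and $\int_0^Th\,dv\le\lambda\sqrt T$,
\begin{align*}
\int_0^Th\,d\rho^T&=h(T)(b-z)+\int_0^T|h'(v)|(\rho^T_v-z)\,dv\\
&\le\frac{b-z}T\int_0^Th\,dv+J\le\lambda^2+\frac{(b-z)^2}{4T}+J .
\end{align*}
This gives \eqref{e:pathbd}. The variables $|\beta_v|/\sqrt v$ have uniformly bounded exponential moments. So does $J$, by Jensen's inequality for the finite measure $\sqrt v(1+v)^{-2}dv$.
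\end{proof}

\begin{Lemma}\label{L:bar}
For all $s,A\ge1$ we have $\Prob(\Omega_{s,A}^c)\le CAe^{-\gc A}$.
\end{Lemma}

\begin{proof}
Let $\tau$ be the first time $u\le s$ at which $\min_xR_u(x)=0$, and let $x_*$ be an $\F_\tau$-measurable minimizer. By the strong Markov property and scaling, there is a constant $C_0$ such that, given $\F_\tau$, with probability at least $1/2$,
\[
|X_u(x)-X_\tau(x)|\le C_0\qquad\text{for }\tau\le u\le\tau+1,\ |x-x_*|\le e^{-\tau}/4 .
\]
Suppose this happens and $j-1<\tau\le u_j:=j\wedge s$, where $1\le j\le\lceil s\rceil$. Put $C_1=C_0+\sup|\mu'|$. Then $R_{u_j}(x_*)\le C_1$, and $\min_{u\le u_j}R_u\ge-C_1$ on the ball of radius $e^{-u_j}/4$ about $x_*$. Rescale this ball to unit size and apply the embedding $W^{1,d+1}\subset L^\infty$ to $(C_1+1-R_{u_j})^+\wedge1$. We get
\[
1\le Ce^{du_j}\int\big(1+e^{-u_j}|\nabla X_{u_j}(x)|\big)^{d+1}\1_{\{\min_{u\le u_j}R_u(x)\ge-C_1,\ R_{u_j}(x)<C_1+1\}}\,dx .
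\]
The Gaussian vector $e^{-u_j}\nabla X_{u_j}(x)$ has bounded variance. It is independent of $(X_u(x))_{u\geq 0}$ because $\nabla k(0)=0$. Take expectations and use Lemma \ref{L:path} on $[0,u_j]$, with $A+C_1+1$ in place of $A$:
\[
\Prob(j-1<\tau\le u_j)\le CAe^{-\gc A}\Big(\frac{1+s}{u_j(1+s-u_j)}\Big)^{3/2}.
\]
The fraction equals $1/u_j+1/(1+s-u_j)$, so we may sum over $j$.
\end{proof}

Let
\[
\Pi_s(x)=1+\sum_{1\le|\mathbf m|\le d}e^{-|\mathbf m|s}|\partial^{\mathbf m}X_s(x)|,\qquad\Sigma_s=\|w_s\Pi_s^d\|_{p,s}^p .
\]
By the chain rule,
\begin{equation}\label{e:der}
e^{-|\mathbf m|s}|\partial^{\mathbf m}w_s|\le Cw_s\Pi_s^d\qquad\text{for }|\mathbf m|\le d .
\end{equation}

\begin{Lemma}\label{L:tail}
Let $s\ge1$ and $1\le\kappa<\alpha$. If $\varphi$ is a deterministic function and $\Delta$ is a random variable with $\E_s|\Delta|^p\le\|\varphi w_s\Pi_s^d\|_{p,s}^p$, then $\|\Delta\|_\kappa\le C\|\varphi\|_{L^2}$. In particular, $\E[\Sigma_s^{1/p}]\le C$.
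\end{Lemma}

\begin{proof}
Fix $x$ and $l=|\mathbf m|\ge1$. Gaussian regression gives
\[
e^{-ls}\partial^{\mathbf m}X_s(x)=\partial^{\mathbf m}k(0)\int_0^se^{-l(s-u)}\,dX_u(x)+\zeta,
\]
where $\zeta$ is centered Gaussian with bounded variance and is independent of $X_\cdot(x)$. Also
\begin{equation}\label{e:rev}
X_s(x)-X_{s-v}(x)=\mu(v)+R_{s-v}(x)-R_s(x).
\end{equation}
Apply \eqref{e:path} on $[0,s]$, so that $b=A$. By \eqref{e:bridge}, the modulus of \eqref{e:rev} becomes at most $Cv+(A+z)v/s+|\beta_v|$. Integrating by parts, we see that on the right-hand side of \eqref{e:path} each $L^q$-norm of $\Pi_s(x)$ is at most
\[
C_q\big(1+(A+z)/s\big)\le3C_qA\big(1+|z-A|/\sqrt s\big).
\]
Let $\iota=0$ if $\alpha<2$ and $\iota=1$ if $\alpha=2$. By \eqref{e:w}, \eqref{e:pathbd} and the Cauchy--Schwarz inequality,
\begin{align*}
e^{ds}\E[(w_s\Pi_s^d)^p(x);\Omega_{s,A}]
&\le\frac{CA^Ce^{(p\gamma-\gc)A}}{(1+s)^\iota}\int_0^\infty ze^{-(p\gamma-\gc)z-(z-A)^2/(8s)}dz\\
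&\le CA^Ce^{(p\gamma-\gc)A}.
\end{align*}
Indeed, $p\gamma>\gc$ if $\alpha<2$, while the integral is at most $CAs$ if $\alpha=2$.

We may assume $\|\varphi\|_{L^2}=1$, so that $\int|\varphi|^p\le1$. For $y\ge e^\gamma$ take $A=\gamma^{-1}\log y$. Lemma \ref{L:bar} and Markov's inequality on $\Omega_{s,A}$ give
\[
\Prob(|\Delta|>y)\le CAe^{-\gc A}+Cy^{-p}A^Ce^{(p\gamma-\gc)A}\le Cy^{-\alpha}(\log y)^C .
\]
This proves the first claim. For the second, take $\varphi=1$ and $\Delta=\Sigma_s^{1/p}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:tail}]
Since $(\gc-\gamma)^2/2\le d/4$, we have $a(t)/a(u)\le Ce^{d(t-u)/2}$ for $0\le u\le t$. Let $1\le u\le t-1$ and put
\[
V=e^{\gamma(X_{u+1}-X_u)-\gamma^2/2}-1,\qquad\partial=e^{-u}\tfrac n{|n|}\cdot\nabla .
\]
Integrating by parts $d$ times in the direction of $n$, we obtain
\begin{align*}
|F_{n,u+1}(f)-F_{n,u}(f)|&=\frac{a(t)}{a(u)}\Big|e^{du}\int\chi_nfw_uV\,dx\Big|\\
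&\le Ce^{-d(t-u)/2}\sum_{l=0}^d\Big|e^{du}\int\chi_n\,\partial^{d-l}(fw_u)\,\partial^lV\,dx\Big| .
\end{align*}
Each field $\partial^lV$ is centered, is independent of $\F_u$, has range $e^{-u}/2$, and has moments bounded uniformly in $u$. Jensen's inequality on each $u$-cell and the second half of the proof of Lemma \ref{L:mom} give
\[
\E\Big|e^{du}\int w\,\partial^lV\,dx\Big|^p\le C\|w\|_{p,u}^p
\]
for deterministic $w$. By \eqref{e:der}, Lemma \ref{L:tail} applies with $\varphi=C(|f|+e^{-u}\|f\|_{C^d})$. Hence
\begin{equation}\label{e:inc}
\|F_{n,u+1}(f)-F_{n,u}(f)\|_\kappa\le Ce^{-d(t-u)/2}[f]_u .
\end{equation}
For $1\le u<2$, direct integration by parts bounds $\|F_{n,u}(f)\|_\kappa$ by $Ca(t)e^{-dt}\|f\|_{C^d}$, and so by the right-hand side of \eqref{e:inc}. Now sum over $u=s-1,s-2,\dots$, using $[f]_u\le e^{(s-u)/4}[f]_s$. This proves the second bound in \eqref{e:tail}. The first follows from \eqref{e:split} with $s=t$, because Lemmas \ref{L:mom} and \ref{L:tail} give
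\begin{equation}\label{e:fine}
\|\Xi_s(f\chi_nw_s)\|_\kappa\le C\|f\|_{L^2}.
\end{equation}

For $d=1$ and the test function $f\1_I$, each integration by parts produces two boundary terms in addition. Their $L^\kappa$-norms are at most $Ca(t)e^{-t}e^{(\kappa-1)\gamma^2u/2}\|f\|_\infty$. Since $(\kappa-1)\gamma^2/2\le\gamma(\gc-\gamma)/2\le1/4$, they too are bounded by the right-hand side of \eqref{e:inc}.
\end{proof}

\section{Proof of Theorem \ref{T:main}}\label{s:pmain}

Fix $L\ge1$ and let $s=t-L$. As $|n|\to\infty$, the ratio $a(t)/a(s)$ tends to $a_L=e^{(\gc-\gamma)^2L/2}$. By \eqref{e:split}, \eqref{e:fine} and Theorem \ref{T:tail},
\begin{equation}\label{e:red}
\limsup_{|n|\to\infty}\E\big|F_n(f)-\Xi_s(a_Lf\chi_nw_s)\big|\le Ce^{-dL/2}\|f\|_{L^2}.
\end{equation}
The next two lemmas treat the remaining term as a triangular array, for $\alpha<2$ and for $\alpha=2$. In both, $f$ is smooth.

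\begin{Lemma}\label{L:stable}
Let $\alpha<2$. For $L,A,H\ge1$ there are continuous radial functions $\psi=\psi_{L,A,H}:\mathbb C\to[0,\infty)$ such that, for every random variable $Y$ with $|Y|\le1$,
\begin{equation}\label{e:array}
\limsup_{|n|\to\infty}\Big|\E\big[Ye^{i\re\Xi_s(f\chi_nw_s\1_{\{R_s<A+H\}})}\big]-\E\big[Ye^{-\int\psi(f)\,dM'}\big]\Big|\le CAe^{-\gc A}.
\end{equation}
Here $C$ does not depend on $L,A,H,f$ or $Y$. Whenever both sides are defined,
\begin{equation}\label{e:scal}
\psi_{L,A+c,H-c}(\theta)=e^{-\gc c}\,\psi_{L,A,H}(e^{\gamma c}\theta).
\end{equation}
\end{Lemma}

\begin{proof}
For a large integer $r$ and a set $B\subset\T^d$ let
\begin{gather*}
\G=\{x:R_u(x)>0\text{ for }r\le u\le s,\ R_s(x)<A+H\},\\
v_B=f\chi_nw_s\1_{\G\cap B},\qquad N_B=e^{ds}|\G\cap B| ,
\end{gather*}
where $|\cdot|$ denotes Lebesgue measure. We shall prove
\begin{equation}\label{e:goal}
\lim_{r\to\infty}\limsup_{|n|\to\infty}\E\Big|\E_r\big[e^{i\re\Xi_s(v_{\T^d})}\big]-e^{-\int\psi(f)\,dM'}\Big|=0 .
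\end{equation}
On $\Omega_{s,A}$ we have $\G=\{R_s<A+H\}$, and $\E_r[Y]\to\E[Y|\F_\infty]$ in $L^1$. So \eqref{e:goal} and Lemma \ref{L:bar} imply \eqref{e:array}.

In the proof of \eqref{e:goal}, constants may depend on $L,A,H,f$, but not on $r$ or on the parameters $\ell,\delta$ below. Note that $|v_B|\le C$. Put
\[
b_r=A+\gc r-X_r,\qquad D_r(x)=b_r(x)^+e^{\gc X_r(x)-dr},\qquad D_r(B)=\int_BD_r(x)\,dx .
\]
As $|n|\to\infty$, $R_r\to b_r$ uniformly and from below, so that
\[
e^{dr}R_r^+e^{-\gc R_r}\to e^{-\gc A}D_r\qquad\text{uniformly.}
\]
As $r\to\infty$, $\min b_r\to\infty$ in probability by (K3). Hence $D_r\to M'$ weakly in probability by (K2). In Steps 1--3 we fix $r$ and regard $X_r$ as a given smooth function.

\smallskip\noindent{\sc Step 1: two moment bounds.}
For $r\le u\le s-1$ let $\pi_u(x)=\Prob_u(x\in\G)$. Lemma \ref{L:path} on $[u,s]$ gives
\begin{equation}\label{e:first}
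e^{d(s-u)}\pi_u(x)\le CR_u(x)e^{-\gc R_u(x)}\1_{\{R_\cdot(x)>0\text{ on }[r,u]\}}.
\end{equation}
In particular, $e^{ds}\pi_r(x)$ is bounded in $x$ and $n$, and
\begin{equation}\label{e:mean}
\limsup_{|n|\to\infty}\E_r[N_B]\le CD_r(B).
\end{equation}

For $\ell\ge4$ let
\[
N_{B,\ell}=e^{2ds}\big|\{(x,x')\in(\G\cap B)^2:|x-x'|\ge\ell e^{-s}\}\big| .
\]
By finite range, pairs at distance at least $e^{-r}/2$ contribute at most $(\E_r[N_B])^2$ to $\E_r[N_{B,\ell}]$. Every other pair satisfies $e^{-u}/2\le|x-x'|<e^{1-u}/2$ for some $u=r+j$ with $j\in\{1,2,\dots\}$ and $s-u>\log(2\ell)-1\ge1$. For such a pair,
\[
\Prob_r(x,x'\in\G)=\E_r[\pi_u(x)\pi_u(x')]\le\tfrac12\E_r[\pi_u(x)^2]+\tfrac12\E_r[\pi_u(x')^2].
\]
By \eqref{e:first} and Lemma \ref{L:path} on $[r,u]$, with $b=R_r(x)^+$,
\[
e^{2ds}\E_r[\pi_u(x)^2]\le Ce^{du}\,e^{dr}be^{-\gc b}\big(j^{-3/2}+(1+s-u)^{-3/2}\big)\,\omega_j(b),
\]
where
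\[
\omega_j(b)=\int_0^\infty z^3e^{-\gc z-(b-z)^2/(4j)}dz\le C .
\]
For each $j$, $\omega_j(b)\to0$ as $b\to\infty$. Therefore
\[
\varepsilon_r:=\sum_{j\ge1}j^{-3/2}\sup_{b\ge\min b_r-1}\omega_j(b)\to0\quad\text{in probability as }r\to\infty .
\]
Given $x$ and $j$, the point $x'$ ranges over a set of volume at most $Ce^{-du}$. Integrating, and summing over $j$, we find
\begin{equation}\label{e:pairs}
\limsup_{|n|\to\infty}\E_r[N_{B,\ell}]\le CD_r(B)\big(D_r(B)+\varepsilon_r+(\log\ell)^{-1/2}\big).
\end{equation}

\smallskip\noindent{\sc Step 2: the field near a point of $\G$.}
Let $O_n$ be an orthogonal matrix with first column $n/|n|$. Set
\[
x_y=x+e^{-s}O_ny,\qquad U_x(y)=(w_s\1_\G)(x_y),\qquad|y|<\ell .
\]
Then $U_x$ belongs to the set $\mathcal U$ of functions on $\{|y|<\ell\}$ with values in $\{0\}\cup[e^{-\gamma H},e^{\gamma A}]$. We give $\mathcal U$ the $L^p$ metric. The map $U\mapsto|\{U\ne0\}|$ is continuous on $\mathcal U$. Since $\G$ is open, $U_x\neq0$ when $x\in\G$.

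To describe the limit of $U_x$, let $\tilde X_v(y)$, $v\ge0$, $y\in\R^d$, be centered Gaussian with covariance $\int_0^{v\wedge v'}k(e^{-u}(y-y'))\,du$. The field
\[
Z_v(y)=\tilde X_v(y)-\int_0^vk(e^{-u}y)\,d\tilde X_u(0)
\]
is independent of $\tilde X_\cdot(0)$. For fixed $y$ it has independent increments and variance $\int_0^v(1-k(e^{-u}y)^2)\,du\le C|y|^2$, so it has a limit $Z_\infty(y)$. Let $\rho_v=|z\mathbf e+W_v|$, with $W$ independent of $Z$. Define
\begin{gather*}
\Delta_v(y)=\int_v^\infty\big(1-k(e^{-u}y)\big)\,d(\mu(u)+\rho_u)-\big(Z_\infty(y)-Z_v(y)\big),\\
\cC=\Big\{y:\inf_{v\ge0}(\rho_v+\Delta_v(y))>0,\ z+\Delta_0(y)<A+H\Big\},\\
U(y)=\1_\cC(y)\,e^{\gamma(A-z-\Delta_0(y))},\\
\cE_\infty=\exp\Big(\lambda\int_0^\infty\frac{\rho_v-z}{(1+v)^2}\,dv-\frac{\lambda^2}2\Big).
\end{gather*}
The first integral converges because $1-k(e^{-u}y)$ and its $u$-derivative are $O(|y|^2e^{-2u})$. Let $\nu$ be the finite measure given by
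\begin{equation}\label{e:nu}
\nu(G)=\sqrt{2/\pi}\,e^{-\gc A}\int_0^{A+H}ze^{\gc z}\,\E[\cE_\infty G(U)]\,dz .
\end{equation}
Functionals on $\mathcal U$ are applied here to the restriction of $U$ to $\{|y|<\ell\}$.

For $0<z<A+H$ we have $\inf\rho>0$, and $\sup_v|\Delta_v(y)|\to0$ in probability as $y\to0$. Thus $\Prob(y\in\cC)\to1$ as $y\to0$. By Fubini's theorem,
\begin{equation}\label{e:pos}
N_*:=|\cC\cap\{|y|<1\}|>0\qquad\nu\text{-almost everywhere.}
\end{equation}

We claim that, for every $x$ and every bounded continuous $G$ on $\mathcal U\setminus\{0\}$,
\begin{equation}\label{e:local}
\lim_{|n|\to\infty}e^{ds}\,\E_r[\1_\G(x)G(U_x)]=D_r(x)\,\nu(G).
\end{equation}
Both sides vanish if $b_r(x)\le0$, so assume $b_r(x)>0$. Put $T=s-r$ and $b=R_r(x)$. For large $|n|$, the field $X_s(x_y)-X_{s-v}(x_y)$, $v\le T$, $|y|<\ell$, has the law of $\tilde X_v(y)$. Apply \eqref{e:path} on $[r,s]$ and recall \eqref{e:rev}. On the right-hand side of \eqref{e:path}, $R_{s-v}(x_y)$ becomes $\rho^T_v+\Delta^T_v(y)$, where
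\begin{multline*}
\Delta^T_v(y)=X_r(x)-X_r(x_y)+\int_v^T\big(1-k(e^{-u}y)\big)\,d(\mu(u)+\rho^T_u)\\
-\big(Z_T(y)-Z_v(y)\big)
\end{multline*}
and $Z$ is independent of $\rho^T$. We have $(1+T)^{3/2}\mathsf p_T(b,z)\to\sqrt{2/\pi}\,b_r(x)z$, and \eqref{e:pathbd} provides domination in $z$ and uniform integrability of $\cE_T$. As $U_x$ is bounded, it remains to show that $\cE_T\to\cE_\infty$ and $U_x(y)\to U(y)$ in probability, for fixed $z\in(0,A+H)$ and $y\ne0$.

By \eqref{e:bridge},
\[
|\rho^T_v-\rho_v|\le v\,(z+b+|W_T|)/T ,
\]
and the coefficient of $v$ is $o(1/\log T)$ almost surely. Integration by parts then gives $\cE_T\to\cE_\infty$ and $\sup_{v\le T}|\Delta^T_v(y)-\Delta_v(y)|\to0$ almost surely. Further, $\Delta_v(y)\to0$ as $v\to\infty$, and for small $\varepsilon>0$
\[
\Prob(\min\rho^T>\varepsilon)=\frac{\mathsf p_T(b-\varepsilon,z-\varepsilon)}{\mathsf p_T(b,z)}\to\Big(1-\frac\varepsilon{b_r(x)}\Big)\Big(1-\frac\varepsilon z\Big).
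\]
So if $v_0$ and then $T$ are large, with probability close to one $\rho^T+\Delta^T(y)$ is positive on $[v_0,T]$, and $\rho+\Delta(y)$ has a positive infimum on $[v_0,\infty)$. On $[0,v_0]$ the first process converges uniformly to the second. Finally, $\min_{v\le v_0}(\rho_v+\Delta_v(y))$ and $\Delta_0(y)$ have no atoms, since each contains the independent nondegenerate Gaussian summand $Z_{v_0}(y)-Z_\infty(y)$. Hence the indicators converge in probability, and \eqref{e:local} follows.

\smallskip\noindent{\sc Step 3: one box.}
For deterministic $w$ let $\Lambda_s(w)=1-\E[e^{i\re\Xi_s(w)}]$. For real $\xi,\xi'$,
\[
|e^{i(\xi+\xi')}-e^{i\xi}-i\xi'|\le C\big(|\xi'|^p+|\xi'||\xi|^{p-1}\big).
\]
Since $\Xi_s$ is centered, Lemma \ref{L:mom} and H\"older's inequality yield
\begin{equation}\label{e:Lip}
|\Lambda_s(w+w')-\Lambda_s(w)|\le C\|w'\|_{p,s}\big(\|w\|_{p,s}+\|w'\|_{p,s}\big)^{p-1}.
\end{equation}
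Let now $w$ be bounded with compact support in $\R^d$. By scaling, the value of $\Lambda_s$ at the function $x_y\mapsto w(y)$ is the same for all $x$ and all large $|n|$. We call it $\Lambda(w)$. It satisfies \eqref{e:Lip} with the norm of $L^p(\R^d)$. For $\theta\in\mathbb C$ and $U\in\mathcal U\setminus\{0\}$ set
\[
G^\ell_\theta(U)=\frac{\Lambda\big(y\mapsto\theta e^{2\pi ie^Ly_1}U(y)\big)}{|\{U\ne0\}|},\qquad
\psi^\ell(\theta)=\int_0^1\nu\big(G^\ell_{\theta e^{2\pi i\phi}}\big)\,d\phi .
\]
By \eqref{e:Lip}, $G^\ell_\theta$ is continuous in $U$. For $\theta$ in a bounded set, it is bounded and Lipschitz in $\theta$, uniformly in $U$ and $\ell$. The average over $\phi$ makes $\psi^\ell$ radial, real and nonnegative.

For the limit field $U$ of Step 2, $G^\ell_\theta(U)$ converges as $\ell\to\infty$. This follows from \eqref{e:Lip} if $|\cC|<\infty$, and from $|\Lambda|\le2$ otherwise. So $\psi^\ell$ converges locally uniformly, and we define $\psi$ as its limit. Replacing $(A,H)$ by $(A+c,H-c)$ leaves $\cC$ unchanged, multiplies $U$ by $e^{\gamma c}$, and multiplies the prefactor in \eqref{e:nu} by $e^{-\gc c}$. This proves \eqref{e:scal}.

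Let $B$ be an open cube. As $\Lambda_s(v_B)=0$ when $N_B=0$,
\begin{equation}\label{e:palm}
\E_r[\Lambda_s(v_B)]=\int_Be^{ds}\,\E_r\Big[\1_\G(x)\frac{\Lambda_s(v_B)}{N_B}\Big]dx .
\end{equation}
The ratio is bounded, by \eqref{e:Lip} with $w=0$. So points $x$ within $\ell e^{-s}$ of $\partial B$ contribute $o(1)$. For any other $x\in\G\cap B$, let $B(x)\subset B$ be the open ball of radius $\ell e^{-s}$ about $x$, and put $N_x'=N_B-N_{B(x)}$. For $0<\delta<1$, \eqref{e:Lip} gives
\begin{equation}\label{e:ratio}
\Big|\frac{\Lambda_s(v_B)}{N_B}-\frac{\Lambda_s(v_{B(x)})}{N_{B(x)}}\Big|\le C\Big(\frac{N_x'}{N_B}\Big)^{1/p}\le C\big(\delta+\1_{\{N_{B(x)}\le\delta\}}+\delta^{-p-1}N_x'\big).
\end{equation}
The integral of $e^{ds}N_x'$ over these $x$ is at most $N_{B,\ell}$.

Since $\chi_n(x_y)=\chi_n(x)e^{2\pi ie^Ly_1}$, another use of \eqref{e:Lip} shows that
\[
\Lambda_s(v_{B(x)})/N_{B(x)}=G^\ell_{f(x)\chi_n(x)}(U_x)+o(1)
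\]
uniformly. By the Lipschitz property, \eqref{e:local} holds for $G^\ell_\theta$ uniformly over bounded sets of $\theta$. So if we substitute this local ratio in \eqref{e:palm}, the integral becomes
\[
\int_BD_r(x)\,\nu\big(G^\ell_{f(x)\chi_n(x)}\big)\,dx+o(1)=\int_B\psi^\ell(f)\,dD_r+o(1).
\]
For the last equality, approximate $\theta\mapsto\nu(G^\ell_\theta)$ by polynomials in $\theta,\bar\theta$ and use the Riemann--Lebesgue lemma.

We bound the three error terms from \eqref{e:ratio} by \eqref{e:mean}, by \eqref{e:local} with the portmanteau theorem, and by \eqref{e:pairs}, respectively. Letting $\ell\to\infty$, we arrive at
\begin{multline}\label{e:box}
\limsup_{|n|\to\infty}\Big|\E_r[\Lambda_s(v_B)]-\int_B\psi(f)\,dD_r\Big|\\
\le CD_r(B)\Big(\delta+\nu(N_*\le\delta)+\delta^{-p-1}\big(D_r(B)+\varepsilon_r\big)\Big).
\end{multline}

\smallskip\noindent{\sc Step 4: the array.}
Cut $\T^d$ into cubes of side $1/r$. Let $\mathcal K$ be the set of points within $e^{-r}$ of their boundaries, and let $B$ run over the open cubes that form $\T^d\setminus\mathcal K$. Given $\F_r$, the variables $\Xi_s(v_B)$ are independent, and $\E_r[e^{i\re\Xi_s(v_B)}]=1-\E_r[\Lambda_s(v_B)]$. Put $y_B=\int_B\psi(f)\,dD_r$, so that $0\le y_B\le CD_r(B)$. Comparing two products whose factors lie in the unit disk, we get
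\[
\Big|\E_r\big[e^{i\re\sum_B\Xi_s(v_B)}\big]-e^{-\sum_By_B}\Big|\le\sum_B\big|\E_r[\Lambda_s(v_B)]-y_B\big|+\sum_By_B^2 .
\]
Since $D_r\to M'$ and $M'$ has no atoms, $\max_BD_r(B)\to0$ in probability. In \eqref{e:box}, sum over $B$, let $r\to\infty$ and then $\delta\downarrow0$, and use \eqref{e:pos}. It follows that the upper limit in $n$ of the right-hand side above tends to $0$ in probability as $r\to\infty$.

For the corridors, Lemma \ref{L:mom} and \eqref{e:mean} give
\[
\limsup_{|n|\to\infty}\E_r|\Xi_s(v_{\mathcal K})|^p\le CD_r(\mathcal K),
\]
and a Gaussian change of measure gives $\E[D_r(\mathcal K)]\le(A+\sqrt r)|\mathcal K|\to0$. Thus $\Xi_s(v_{\mathcal K})$ is negligible, and $\sum_By_B\to\int\psi(f)\,dM'$ in probability. The variable in \eqref{e:goal} is bounded by $2$, so \eqref{e:goal} follows from Fatou's lemma.
\end{proof}

\begin{Lemma}\label{L:gauss}
Let $\alpha=2$ and $\sigma_0=e^{dg_0/2}/\sqrt{8\pi}$. Then
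\[
\lim_{L\to\infty}\limsup_{|n|\to\infty}\E\Big|\E_s\big[e^{i\re\Xi_s(a_Lf\chi_nw_s)}\big]-e^{-\sigma_0\int|f|^2dM'}\Big|=0 .
\]
\end{Lemma}

\begin{proof}
Here $\gamma^2=d/2$. Put $v=fw_s$, $S=\Xi_s(a_L\chi_nv)$ and $V=\E_s[(\re S)^2]$. The vector $\eta=e^{-s}n$ satisfies $|\eta|=e^L$ and $a_L^2=|\eta|^{d/2}$.

Given $\F_s$, $\re S$ is a sum over $s$-cells of centered variables, with a dependency graph of degree less than $3^d$. Let $\mathcal L$ be the sum of their conditional third absolute moments. For such a sum, the Wasserstein distance to the centered normal law of variance $V$ is at most $C\mathcal L/V$ \cite[Section 4.7]{CGS}. Hence
\[
\big|\E_s[e^{i\re S}]-e^{-V/2}\big|\le C\min(V,\mathcal L/V)\le C\sqrt{\mathcal L}.
\]
Since $3<\alpha^2$, Lemma \ref{L:mom} gives $\mathcal L\le C_{f,L}\Sigma_s\max w_s$. This tends to $0$ in probability by \eqref{e:w} and Lemmas \ref{L:bar} and \ref{L:tail}.

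It remains to compute $V=\frac12\E_s|S|^2+\frac12\re\E_s[S^2]$. The covariance kernel of $\Xi_s$ is $e^{2ds}\Gamma(e^s(x-x'))$, where $\Gamma=e^{\gamma^2K}-1$. With $\hat v(m)=\int v\chi_{-m}\,dx$ and $\hat\Gamma(\omega)=\int_{\R^d}\Gamma(y)e^{-2\pi i\omega\cdot y}dy$, we have
\begin{align*}
\E_s|S|^2&=e^{ds}\sum_m|\eta|^{d/2}\hat\Gamma(e^{-s}m)\,|\hat v(m-n)|^2,\\
\E_s[S^2]&=e^{ds}\sum_m|\eta|^{d/2}\hat\Gamma(e^{-s}m)\,\hat v(m-n)\hat v(-m-n).
\end{align*}
We can write $\Gamma(y)=|y|^{-d/2}\phi_1(y)+\phi_2(y)$ with $\phi_1,\phi_2\in C_c^\infty(\R^d)$ and $\phi_1(0)=e^{dg_0/2}$. The function $|y|^{-d/2}$ is its own Fourier transform. So $\hat\Gamma$ is bounded, and $\hat\Gamma(\omega)\sim e^{dg_0/2}|\omega|^{-d/2}$ as $|\omega|\to\infty$. Consequently there are $\delta_L\to0$ such that, for all $\omega$,
\begin{align*}
\big||\eta|^{d/2}\hat\Gamma(\omega)-e^{dg_0/2}\big|&\le\delta_L(1+|\omega-\eta|)^{2d},\\
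|\eta|^{d/2}|\hat\Gamma(\omega)|&\le\delta_L(1+|\omega-\eta|)^d(1+|\omega+\eta|)^d .
\end{align*}
For the first bound, use the asymptotics if $|\omega-\eta|\le|\eta|^{1/2}$ and boundedness otherwise. For the second, note that the product of the two weights is at least $|\eta|^d$.

By Parseval's identity and \eqref{e:der},
\[
e^{ds}\sum_m(1+e^{-s}|m|)^{2d}|\hat v(m)|^2\le C_f\Sigma_s .
\]
With the Cauchy--Schwarz inequality, this gives
\[
\big|V-\tfrac12e^{dg_0/2}\|v\|_{2,s}^2\big|\le C_f\delta_L\Sigma_s .
\]
Finally, by (K2),
\[
\|v\|_{2,s}^2=\sqrt{1+s}\int|f|^2e^{\gc X_s-ds}dx\to\sqrt{2/\pi}\int|f|^2dM'
\]
in probability. Since $(\Sigma_s)_{s\ge1}$ is tight and $\frac14\sqrt{2/\pi}=1/\sqrt{8\pi}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:main}]
We first show that, for the reference field, some $\sigma_0\in(0,\infty)$ and every bounded random variable $Y$,
\begin{equation}\label{e:ref}
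\lim_{|n|\to\infty}\E\big[Ye^{i\re F_n(f)}\big]=\E\big[Ye^{-\sigma_0\int|f|^\alpha dM'}\big].
\end{equation}
For $\alpha=2$ this follows from \eqref{e:red} and Lemma \ref{L:gauss}, because $\E_s[Y]\to\E[Y|\F_\infty]$ in $L^1$. The next two steps treat $\alpha<2$.

\smallskip\noindent{\sc The form of the limit.}
Lemmas \ref{L:mom} and \ref{L:path} give
\begin{align*}
\E\big[|\Xi_s(f\chi_nw_s\1_{\{R_s\ge A+H\}})|^p;\Omega_{s,A}\big]
&\le C\|f\|_\infty^pA\int_{A+H}^\infty ze^{-(p\gamma-\gc)(z-A)}dz\\
&\le C\|f\|_\infty^pA(A+H)e^{-(p\gamma-\gc)H}.
\end{align*}
Fix $c\in\R$. For large $j$ take $(L,A,H)=(j,j+c,j^2-c)$ and write $\psi_j^c(\theta)=\psi_{L,A,H}(a_L\theta)$. Apply the last bound and Lemma \ref{L:stable} to $a_Lf$, and combine them with \eqref{e:red} and Lemma \ref{L:bar}. This yields
\begin{equation}\label{e:cauchy}
\lim_{j\to\infty}\limsup_{|n|\to\infty}\Big|\E\big[Ye^{i\re F_n(f)}\big]-\E\big[Ye^{-\int\psi^c_j(f)\,dM'}\big]\Big|=0,
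\end{equation}
where the convergence in $j$ is uniform over smooth $f$ with $\|f\|_\infty$ bounded. The first expectation does not depend on $j$ and the second does not depend on $n$. So both converge, and to the same limit.

Take $Y=1$ and $f\equiv\theta$. The Laplace transform of $M'(\T^d)$ is a homeomorphism of $[0,\infty]$ onto $[0,1]$. Hence $\psi^c_j(\theta)$ tends to a limit $\psi_*(\theta)\in[0,\infty]$, which is radial and does not depend on $c$. By \eqref{e:scal},
\[
\psi_*(\theta)=e^{-\gc c}\psi_*(e^{\gamma c}\theta)\qquad\text{for all }c\in\R .
\]
Thus $\psi_*(\theta)=\sigma_0|\theta|^\alpha$ for some $\sigma_0\in[0,\infty]$. The family $F_n(1)$ is tight by Theorem \ref{T:tail}, which excludes $\sigma_0=\infty$. The uniformity in \eqref{e:cauchy} now shows that $\psi^0_j\to\psi_*$ locally uniformly. So \eqref{e:cauchy} implies \eqref{e:ref}.

\smallskip\noindent{\sc The limit is not zero.}
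If $\sigma_0=0$, then $F_n(1)\to0$ in probability, and hence in $L^1$ by Theorem \ref{T:tail}. We show that this is impossible. In this step let $s=t+2$, and let $x_*$ be an $\F_s$-measurable maximizer of $w_s$. Put $\zeta=\operatorname{sign}(X_{s+1}(x_*)-X_s(x_*))$. By (K1) and the Cameron--Martin formula,
\[
\E_s[\zeta F_n(1)]=\frac{a(t)}{a(s)}\int_{\R^d}(\chi_nw_s)(x_*+e^{-s}y)\,\varphi(y)\,dy,
\]
where, with $\mathcal N$ standard normal,
\[
\varphi(y)=\E\Big[\operatorname{sign}\Big(\mathcal N+\gamma\int_0^1k(e^uy)\,du\Big)\Big].
\]
The function $\varphi$ is nonnegative, vanishes for $|y|\ge1/2$, and is bounded away from zero on a ball $B_0$ about $0$. For $|y|\le1/2$, the phase of $\chi_n(x_*+e^{-s}y)$ differs from that of $\chi_n(x_*)$ by at most $\pi e^{-2}<1$. Therefore
\[
\int_{B_0}w_s(x_*+e^{-s}y)\,dy\le C\,\E_s|F_n(1)| .
\]
The embedding $W^{d,p}(B_0)\subset C(\overline{B_0})$ is compact. By Ehrling's lemma, for every $\varepsilon>0$ we thus have $\|\cdot\|_\infty\le\varepsilon\|\cdot\|_{W^{d,p}}+C_\varepsilon\|\cdot\|_{L^1}$ on $B_0$. Together with \eqref{e:der}, this gives
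\[
\E[\max w_s]\le C\varepsilon\,\E[\Sigma_s^{1/p}]+C_\varepsilon'\,\E|F_n(1)| .
\]
The left-hand side is bounded away from $0$ by (K3), and $\E[\Sigma_s^{1/p}]\le C$. Choosing $\varepsilon$ small, we get $\liminf\E|F_n(1)|>0$. Hence $\sigma_0>0$.

\smallskip\noindent{\sc General covariances.}
The difference $K_\Phi(x,y)-K(x-y)$ is smooth and symmetric. Expand it as $\sum_{m,m'}q_{m,m'}\chi_m(x)\overline{\chi_{m'}(y)}$ and put
\[
K_-(x,y)=\sum_m\Big(\sum_{m'}|q_{m,m'}|\Big)\chi_m(x-y),\qquad K_+=K_\Phi-K+K_- .
\]
Both kernels are real, smooth and positive semidefinite, the second by diagonal dominance. They are therefore covariances of smooth Gaussian fields $\Psi_\pm$. With independent summands on each side, $\Phi+\Psi_-$ and $X_\infty+\Psi_+$ have the same law. Gluing along this common law, we may assume that $\Phi=X_\infty+\Psi$ with $\Psi=\Psi_+-\Psi_-$. No independence between $\Psi$ and $X$ is claimed.

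Mark the objects built from $\Phi$ by a superscript. The definitions by mollification give
\begin{gather*}
F^\Phi_n(f)=F_n(f\Upsilon),\qquad\Upsilon(x)=e^{\gamma\Psi(x)-\gamma^2(g(x,x)-g_0)/2},\\
\Upsilon^\alpha\,dM'=e^{-\gc(\gc-\gamma)g_0/2}\,d\cM^\Phi .
\end{gather*}
It remains to insert the random function $f\Upsilon$ in \eqref{e:ref}. Set
\[
\|\phi\|_*=\sum_m(1+|m|)^{2d+1}|\hat\phi(m)|,\qquad F_n^*=\sum_m(1+|m|)^{-2d-1}|F_n(\chi_m)| .
\]
Then, pathwise and for all smooth $\phi$,
\begin{equation}\label{e:op}
|F_n(\phi)|\le F_n^*\|\phi\|_*,\qquad\text{and}\qquad\sup_{|n|\ge3}\|F_n^*\|_\kappa<\infty\quad(1\le\kappa<\alpha)
\end{equation}
by Theorem \ref{T:tail}. As $Y$ is arbitrary, \eqref{e:ref} holds for random test functions that take finitely many smooth values. Such functions approximate $f\Upsilon$ in probability in the separable norm $\|\cdot\|_*$, which dominates the supremum norm. By \eqref{e:op}, \eqref{e:ref} therefore holds for $f\Upsilon$. This is \eqref{e:main} with
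\[
\sigma=\sigma_0\,e^{-\gc(\gc-\gamma)g_0/2}.
\]
This constant does not depend on $\Phi$, and it equals $1/\sqrt{8\pi}$ when $\alpha=2$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:one}]
Constant test functions in \eqref{e:main} give the convergence in law. By Fernique's theorem for $\Psi_\pm$, the variable $\|\Upsilon\|_*$ has moments of all orders. So \eqref{e:op} and H\"older's inequality show that $F_n^\Phi(1)$ is bounded in $L^\kappa$ for every $\kappa<\alpha$. The moments then converge by uniform integrability.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C:int}]
Shrink $[0,1]$ to $I=[0,1/2]\subset\T$. This doubles the frequency, halves the masses of $M$ and $M'$, and lowers $g$ by $\log2$. The assertion is invariant under these changes, because
\[
\alpha\big(1-(\gc-\gamma)^2/2\big)=1+\gc(\gc-\gamma)/2 .
\]

For smooth $f$ write $f\1_I=f_1+f_2\1_I$, where $f_1,f_2$ are smooth and bounded by $\|f\|_\infty$, and $f_2$ is supported in a small neighborhood of $\partial I$. Theorem \ref{T:tail} gives $\limsup_n\|F_n(f_2\1_I)\|_1\le C\|f_2\|_{L^2}$, and $M'$ has no atoms. Hence \eqref{e:ref} holds for $f\1_I$.

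The difference $K_\Phi-K$ on $I^2$ extends to a smooth symmetric function on $\T^2$. So the coupling in the last step of the preceding proof gives $\Phi=X_\infty+\Psi$ on $I$. By Theorem \ref{T:tail}, \eqref{e:op} holds for $\phi\mapsto F_n(\phi\1_I)$, with $F_n(\chi_m\1_I)$ in the definition of $F_n^*$. The same step therefore proves \eqref{e:main} for $f\1_I$.

Finally, write the frequency as $n+\vartheta$ with $n\in\Z$ and $0\le\vartheta<1$, and pass to a subsequence along which $\vartheta$ converges. On $I$, the functions $e^{2\pi i\vartheta x}$ are restrictions of functions that converge in $C^\infty(\T)$. By \eqref{e:op} they may be replaced by their limit, which has modulus one on $I$. Since $a(\log(n+\vartheta))/a(\log n)\to1$, every such subsequence has the stated limit.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aco} J. Acosta, Tightness of the recentered maximum of log-correlated Gaussian fields, \emph{Electron. J. Probab.} 19 (2014).
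\bibitem{Aid} E. A\"id\'ekon, Convergence in law of the minimum of a branching random walk, \emph{Ann. Probab.} 41 (2013).
\bibitem{AH} L.-P. Arguin and J. Hamdan, On the Fourier coefficients of critical Gaussian multiplicative chaos, arXiv:2510.24424.
\bibitem{AN} C. Atherfold and J. Najnudel, The Fourier coefficients of the critical holomorphic multiplicative chaos, arXiv:2508.13849.
\bibitem{vBE} B. von Bahr and C.-G. Esseen, Inequalities for the $r$th absolute moment of a sum of random variables, $1\le r\le2$, \emph{Ann. Math. Statist.} 36 (1965).
\bibitem{BH} F. Bertacco and M. Hairer, How does the supercritical GMC converge?, arXiv:2504.06956.
\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni, Convergence in law of the maximum of the two-dimensional discrete Gaussian free field, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{CCFG} Y. Cai, B. Chen, X. Fang and F. Guo, Fourier asymptotics of critical Gaussian multiplicative chaos on the circle, arXiv:2610.05985.
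\bibitem{CGS} L. H. Y. Chen, L. Goldstein and Q.-M. Shao, \emph{Normal Approximation by Stein's Method}, Springer, 2011.
\bibitem{CHQW} X. Chen, Y. Han, Y. Qiu and Z. Wang, Harmonic analysis of Mandelbrot cascades -- in the context of vector-valued martingales, arXiv:2409.13164.
\bibitem{CLQ} Y. Chen, Z. Lin and Y. Qiu, Exact values of Fourier dimensions of Gaussian multiplicative chaos on high dimensional torus, preprint, 2025.
\bibitem{CN} R. Chhaibi and J. Najnudel, On the circle, Gaussian multiplicative chaos and beta ensembles match exactly, arXiv:1904.00578.
\bibitem{DRSV1} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Critical Gaussian multiplicative chaos: convergence of the derivative martingale, \emph{Ann. Probab.} 42 (2014).
\bibitem{DRSV2} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Renormalization of critical Gaussian multiplicative chaos and KPZ relation, \emph{Comm. Math. Phys.} 330 (2014).
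\bibitem{GV} C. Garban and V. Vargas, Harmonic analysis of Gaussian multiplicative chaos on the circle, arXiv:2311.04027.
\bibitem{IKM} A. Iksanov, K. Kolesko and M. Meiners, Stable-like fluctuations of Biggins' martingales, \emph{Stochastic Process. Appl.} 129 (2019).
\bibitem{JSW} J. Junnila, E. Saksman and C. Webb, Decompositions of log-correlated fields with applications, \emph{Ann. Appl. Probab.} 29 (2019).
\bibitem{Lac} H. Lacoin, Critical Gaussian multiplicative chaos revisited, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 60 (2024); arXiv:2209.06683.
\bibitem{Lac2} H. Lacoin, Convergence for complex Gaussian multiplicative chaos on phase boundaries, arXiv:2301.05274.
\bibitem{LQT} Z. Lin, Y. Qiu and M. Tan, Harmonic analysis of multiplicative chaos, Part I, preprint, 2024.
\bibitem{Mad} T. Madaule, Maximum of a log-correlated Gaussian field, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015).
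\bibitem{MRV} T. Madaule, R. Rhodes and V. Vargas, Glassy phase and freezing of log-correlated Gaussian potentials, \emph{Ann. Appl. Probab.} 26 (2016).
\bibitem{OV} M.-A. Orsoni and W. Verreault, Fourier decay of Gaussian multiplicative chaos and boundary geometry, arXiv:2609.11761.
\bibitem{Remy} G. Remy, The Fyodorov--Bouchaud formula and Liouville conformal field theory, \emph{Duke Math. J.} 169 (2020).
\bibitem{RV} R. Rhodes and V. Vargas, Gaussian multiplicative chaos and applications: a review, \emph{Probab. Surv.} 11 (2014).
\bibitem{Rob} M. I. Roberts, A simple path to asymptotics for the frontier of a branching Brownian motion, \emph{Ann. Probab.} 41 (2013).
\bibitem{Wong} M. D. Wong, Power variations of critical Gaussian multiplicative chaos and their spectral applications, arXiv:2609.35681.
\end{thebibliography}

\end{document}
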